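\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\Halg}{H^{\mathrm{alg}}}
\newcommand{\val}[1]{\langle #1\rangle}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\rad}{rad}

\begin{document}
\title{Kodaira Fibrations with Random Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A surface bundle with fiber genus $g\ge 3$ over a surface of genus $b$ is specified by $2b$ mapping classes satisfying one relation. We choose these mapping classes at random from a fixed, sufficiently large finite set and let $b$ grow. We prove that the probability of obtaining a Kodaira fibration converges to $1/N_g$, where $N_g$ is a positive integer depending only on $g$. With probability tending to $1$, the only obstruction is a congruence condition on the homology class of the base, and it disappears on an unramified cover of degree $N_g$. Thus, in this model, almost every surface-by-surface group has a subgroup of bounded index that is the fundamental group of a Kodaira surface.
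\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $f\colon S\to B$ be a smooth morphism with connected fibers from a complex projective surface to a curve. One calls $f$ a Kodaira fibration, and $S$ a Kodaira surface, when the fibers vary in moduli. The fiber genus $g$ is then at least $3$ and the signature of $S$ is positive.

Topologically, such a fibration is a bundle over a closed surface $\Sigma_b$ of genus $b$, with fiber a closed oriented surface $F$ of genus $g$. Write $\Gamma=\Mod(F)$ for the mapping class group. Bundles of this kind are classified by their monodromy $\rho\colon\pi_1(\Sigma_b)\to\Gamma$, and every homomorphism $\rho$ occurs \cite[Section 5.6]{FM}. The bundle $E_\rho$ attached to $\rho$ gives an extension
\begin{equation}\label{extension}
1\to\pi_1(F)\to G_\rho=\pi_1(E_\rho)\to\pi_1(\Sigma_b)\to 1.
\end{equation}
The following problem is the point of departure of Flapan's paper \cite{flapan}; see also \cite{catanese}.

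\begin{question}\label{question}
Which of the groups $G_\rho$ are fundamental groups of Kodaira surfaces?
\end{question}

We say that $\rho$ is \emph{Kodaira} if $E_\rho$ is isomorphic to a Kodaira fibration as a smooth bundle with oriented fibers, for one of the two orientations of $\Sigma_b$. By a result of Kotschick \cite[Proposition 1]{kotschick}, this is equivalent to $G_\rho$ being the fundamental group of a Kodaira surface.

Earlier work on Question \ref{question} consists mostly of examples and of necessary conditions. Arapura \cite{arapura} shows that the connected monodromy group on $H_1(F)$ must be semisimple of Hermitian type, and Flapan \cite{flapan} studies the possible groups when $g=3$. Further restrictions concern the invariant cohomology \cite{bregman,vidussi} and the ratio of the Chern numbers \cite{lin}. Baykur \cite{baykur} constructs infinite families of non-holomorphic bundles with fixed genera and nonzero signature. One might conclude that Kodaira fibrations are rare among surface bundles. We show that, for a natural way of counting, they make up a positive proportion.

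\begin{defn}\label{model}
A finite subset $A\subset\Gamma$ is \emph{admissible} if $1\in A$ and the commutators of elements of $A$ generate $\Gamma$. We put
\[
\Omega_b(A)=\Big\{(\alpha_1,\beta_1,\dots,\alpha_b,\beta_b)\in A^{2b}\ \Big|\ \prod_{i=1}^b[\alpha_i,\beta_i]=1\Big\}
\]
and regard its elements as homomorphisms $\pi_1(\Sigma_b)\to\Gamma$. A property holds for \emph{almost every} $\rho$ if the proportion of $\Omega_b(A)$ on which it holds tends to $1$ as $b\to\infty$.
\end{defn}

For $g\ge3$ the group $\Gamma$ is finitely generated and perfect, so every large enough ball in a word metric is admissible. Our main result is Theorem \ref{main theorem}, which has the following consequence.

\begin{thm}\label{intro theorem}
For every $g\ge3$ there is an integer $N_g\ge1$ such that the following hold for every admissible set $A$.
\begin{enumerate}
\item The proportion of $\rho\in\Omega_b(A)$ that are Kodaira tends to $1/N_g$ as $b\to\infty$.
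\item For almost every $\rho$, the bundle $E_\rho$ becomes a Kodaira fibration over some unramified cyclic cover of $\Sigma_b$ of degree $N_g$.
\item If $g\ge4$, then almost every $\rho$ is Kodaira if and only if the signature of $E_\rho$ is divisible by $4N_g$.
\end{enumerate}
\end{thm}

For $g\ge4$, the number $4N_g$ is the greatest common divisor of the signatures of all genus $g$ Kodaira fibrations. The congruence in (3) is therefore trivially necessary, and the theorem says that there is almost never any other obstruction. For instance, Bryan and Donagi \cite[Theorem 1.1]{BD} construct a Kodaira fibration with fiber genus $4$ and signature $16$. Hence $N_4$ divides $4$, and asymptotically at least a quarter of the genus $4$ bundles in $\Omega_b(A)$ are Kodaira fibrations.

The theorem answers Question \ref{question} only for almost every $\rho$, and we do not compute $N_g$. Note also that we count homomorphisms rather than isomorphism classes of bundles. Indeed, the heart of the proof is that almost every bundle is determined up to isomorphism by $b$ and by the class of its base in $H_2(\Gamma,\Z)$. For $g\ge4$ this class is equivalent to the signature.

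The closest precedent for that classification is the work of Dunfield and Thurston \cite[Section 6]{DT}. They show that surjections from a surface group of large genus onto a fixed \emph{finite} group are classified by their homology class. For an infinite group one has the stable classification of Livingston \cite{livingston} and Zimmermann \cite{zimmermann}: surjections with the same class become equivalent after enough handles with trivial monodromy are added to the base. Auroux \cite{auroux} proves a stable classification of Lefschetz fibrations in a similar spirit. Stable results do not suffice here, because we may not add handles and must work with those the bundle already has.

Our strategy is to compare the number of trivial handles that are needed with the number that are available. The partial products of the commutators $[\alpha_i,\beta_i]$ trace a path in the universal central extension of $\Gamma$. Using Mosher's theorem that $\Gamma$ is automatic \cite{mosher}, we show that the number of handles needed is linear in the radius of this path, whatever its length. For a random bundle, Carne's inequality \cite{carne} shows that the radius is $o(b)$, while a positive fraction of the $b$ handles are trivial. It remains to find one holomorphic bundle of this shape with the right class. We obtain it as a ramified base change of a Kodaira fibration from a finite list.

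The paper is arranged as follows. Section \ref{section classes} constructs Kodaira fibrations with surjective monodromy in all sufficiently positive classes satisfying the congruence condition. Section \ref{section words} encodes bundles as words and describes the effect of base change. Section \ref{section classification} proves the classification of bundles with many trivial handles, and Section \ref{section random} shows that it applies to almost every bundle. Theorem \ref{main theorem} is stated and proved in Section \ref{section main}.

\section{Kodaira Fibrations with Prescribed Homology Class}\label{section classes}

Fix $g\ge3$ from now on, and put $H=H_2(\Gamma,\Z)$. The \emph{class} of $\rho$ is $c(\rho)=\rho_*[\Sigma_b]\in H$. The group $H$ is finitely generated of rank one, and it is infinite cyclic if $g\ge4$ \cite{KS}. By Meyer \cite{meyer}, there is a homomorphism $\sigma\colon H\to\Z$ with image $4\Z$ such that $\sigma(c(\rho))$ is the signature of $E_\rho$.

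\begin{defn}
Let $\Halg\subset H$ be the subgroup generated by the classes of genus $g$ Kodaira fibrations, and let $N_g=[H:\Halg]$.
\end{defn}

This index is finite because Kodaira fibrations exist in every genus $g\ge3$ and have positive signature. We will refine the usual construction of such fibrations from hyperplane sections of the Satake compactification, as described in \cite{catanese} and \cite[Section 2]{flapan}. We use the following form of the Lefschetz theorem.

\begin{thm}[{\cite[Theorem 1.1]{FL}}]\label{lefschetz}
Let $\phi\colon M\to\mathbb{P}^n$ be a morphism from a smooth connected complex variety, and let $L$ be a general linear subspace of codimension less than $\dim\phi(M)$. Then $\phi^{-1}(L)$ is irreducible and $\pi_1(\phi^{-1}(L))\to\pi_1(M)$ is surjective.
\end{thm}

Passing to a level structure would shrink the monodromy group, so we first replace the moduli stack by a suitable variety.

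\begin{lem}\label{model lemma}
There are an irreducible projective variety $Y$, a smooth open subset $Y^\circ$ whose complement has codimension at least $2$, and a smooth family of genus $g$ curves over $Y^\circ$ such that
\begin{enumerate}
\item the monodromy $\pi_1(Y^\circ)\to\Gamma$ is surjective;
\item every genus $g$ Kodaira fibration is a pullback of this family.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M=\mathcal{M}_g[3]$ be the fine moduli space of curves with symplectic level $3$ structure, with its action of $\Phi=Sp(2g,\Z/3)$. Let $M^*$ be the normalization, in the function field of $M$, of the Satake compactification of the coarse space $\mathcal{M}_g$. Since $g\ge 3$, the boundary $M^*\setminus M$ has codimension $2$. Let $R$ be the regular representation of $\Phi$, and let $\mathbb{P}^\circ\subset\mathbb{P}(R)$ be the locus where $\Phi$ acts freely. Its complement has codimension at least $2$. Set
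\[
Y=(M^*\times\mathbb{P}(R))/\Phi,\qquad Y^\circ=(M\times\mathbb{P}^\circ)/\Phi.
\]
The universal curve descends to $Y^\circ$. If $\mathcal{T}$ denotes Teichm\"uller space, then $Y^\circ$ is the quotient of the connected manifold $\mathcal{T}\times\mathbb{P}^\circ$ by a free action of $\Gamma$. This gives (1).

A Kodaira fibration over $B$ determines a $\Phi$-torsor $B'\to B$ and an equivariant map $B'\to M$. For (2) we need an equivariant map $B'\to\mathbb{P}^\circ$. Twist the vector bundle $(B'\times R)/\Phi$ on $B$ so that it is globally generated. Since $B$ is a curve, a general section avoids the cone over $\mathbb{P}(R)\setminus\mathbb{P}^\circ$ in every fiber, and so defines such a map.
\end{proof}

\begin{prop}\label{large classes}
There is an integer $\sigma_0>0$ such that every $x\in\Halg$ with $\sigma(x)\ge\sigma_0$ is the class of a Kodaira fibration whose monodromy is onto $\Gamma$.
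\end{prop}

\begin{proof}
By Lemma \ref{model lemma}, the group $\Halg$ is generated by the classes of finitely many irreducible complete curves $C_1,\dots,C_r\subset Y^\circ$ over which the family is not isotrivial. Let $C$ be their union. Take a line bundle on $Y$ so ample that its sections vanishing on $C$ generate the ideal of $C$ and embed $Y\setminus C$. Let $X$ be the common zero set of $\dim Y-2$ general such sections.

By Bertini's theorem and Theorem \ref{lefschetz}, the set $X\cap(Y^\circ\setminus C)$ is a smooth irreducible surface whose fundamental group surjects onto $\Gamma$. The set $X\setminus Y^\circ$ is finite, and $X$ is smooth of dimension $2$ at a general point of each $C_i$. Every component of $X$ has dimension at least $2$, so $X$ is an irreducible surface with finitely many singular points. Resolve those that lie in $Y^\circ$, and call the resulting projective surface $X'$. The preimage $X^\circ\subset X'$ of $Y^\circ$ is smooth and has finite complement. It contains the strict transforms $C_i'$, which map birationally to the $C_i$, and $\pi_1(X^\circ)\to\Gamma$ is onto.

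A general member of any very ample linear system on $X'$ is a smooth complete curve in $X^\circ$. By Theorem \ref{lefschetz} its monodromy is surjective, so it carries a Kodaira fibration. Fix one such curve $D$. Its class $[D]$ lies in $\Halg$ and has positive signature.

For given integers $n_i$, the divisor $\sum n_iC_i'+kD$ is very ample for all large $k$. Let $B$ be a general member of its linear system. Then $B-\sum n_iC_i'-kD$ is the divisor of a rational function that is regular and nonzero at the points of $X'\setminus X^\circ$. Choose a path from $0$ to $\infty$ in $\mathbb{P}^1$ that misses the values at those points. The closure of its preimage is a compact $3$-chain in $X^\circ$ bounding this divisor. Hence $B$ has class $\sum n_i[C_i]+k[D]$ in $H$. The proposition follows by applying this to representatives of the finitely many cosets of $\Z[D]$ in $\Halg$.
\end{proof}

\section{Surface Bundles as Words}\label{section words}

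Since $\Gamma$ is perfect, it has a universal central extension
\[
1\to H\to\tG\to\Gamma\to1.
\]
We write $H$ additively and $\tG$ multiplicatively.

A \emph{letter} is a pair $h=(\alpha,\beta)\in\Gamma\times\Gamma$. Its \emph{value} $\val{h}\in\tG$ is the commutator of arbitrary lifts of $\alpha$ and $\beta$. The letter $e=(1,1)$ is the \emph{trivial handle}. A \emph{word} $V=h_1\cdots h_n$ has length $\ell(V)=n$ and value $\val{V}=\val{h_1}\cdots\val{h_n}$. We call $V$ \emph{full} if the entries of its letters generate $\Gamma$, and \emph{closed} if $\val V\in H$.

Let $\Sigma_{n,1}$ be the oriented surface of genus $n$ with one boundary circle. Using the standard basis of its fundamental group, a word of length $n$ is the same as a homomorphism $\pi_1(\Sigma_{n,1})\to\Gamma$. A closed word $V$ defines a homomorphism $\rho_V\colon\pi_1(\Sigma_n)\to\Gamma$, and Hopf's formula gives
\[
c(\rho_V)=\val V.
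\]
We say that $V$ is Kodaira if $\rho_V$ is. Reversing the order of the letters and exchanging the two entries of each gives a word $V^-$ of value $\val V^{-1}$. It describes the same bundle with the opposite orientation of the base.

Write $V\simeq V'$ if the two words have the same length $n$ and differ by a diffeomorphism of $\Sigma_{n,1}$ fixing the boundary pointwise. By the Dehn--Nielsen--Baer theorem, this means that they differ by an automorphism of $\pi_1(\Sigma_{n,1})$ fixing the boundary element. The relation $\simeq$ is compatible with concatenation, and equivalent closed words define isomorphic oriented bundles.

Part (2) of the next lemma is the theorem of Livingston and Zimmermann \cite{livingston,zimmermann}, in a version relative to the boundary. We include the bordism proof, following \cite[Section 6]{DT}.

\begin{lem}\label{moves}
Let $V$ and $V'$ be words.
\begin{enumerate}
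\item If $V$ is closed, then $VV'\simeq V'V$.
\item If $V$ and $V'$ are full and $\val V=\val{V'}$, then $Ve^m\simeq V'e^{m'}$ for some $m,m'\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Split the standard basis as $(\mathbf{v},\mathbf{v}')$ according to the two words, and let $t$ be the product of the commutators of the pairs in $\mathbf{v}$. The basis $(t\mathbf{v}'t^{-1},\mathbf{v})$ has the same boundary element. Since $t$ maps to $1\in\Gamma$, the word read in this basis is $V'V$.

(2) Let $K$ be a $K(\Gamma,1)$. Represent $V$ and $V'$ by maps $\Sigma\to K$ and $\Sigma'\to K$ that agree on the boundary circle. The closed surface $\Sigma\cup(-\Sigma')$ has class $\val V\val{V'}^{-1}$, which is trivial. Oriented bordism agrees with homology in degree $2$, so the map extends over a compact connected oriented $3$-manifold bounding this surface. View the $3$-manifold as a cobordism from $\Sigma$ to $\Sigma'$ that is a product along the boundary circle. It can be built by attaching $m$ handles of index $1$ and then $m'$ handles of index $2$.

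Because $\pi_1(\Sigma)\to\Gamma$ is onto, we may slide one foot of each $1$-handle around a loop in $\Sigma$ so that the loop running over that handle becomes null-homotopic in $K$. The belt circle of the handle is null-homotopic too. The level surface between the $1$-handles and the $2$-handles is therefore described by $Ve^m$. Turning the cobordism upside down shows that it is also described by $V'e^{m'}$.
\end{proof}

\begin{lem}\label{covers}
Let $V$ be a closed word.
\begin{enumerate}
\item If $V$ is Kodaira, then so is $V^de^m$ for all $d\ge2$ and $m\ge0$.
\item For every $N\ge1$, the word $V^Ne$ describes the pullback of the bundle of $Ve$ to an unramified cyclic cover of degree $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $B$ be the base of the Kodaira fibration and let $\Delta\subset B$ be a disc. Form the degree $d$ cover $B'\to B$ that is trivial outside $\Delta$ and has simple branch points in $\Delta$ with monodromies
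\[
(1\,2),(1\,2),(2\,3),(2\,3),\dots,(d-1\ d),(d-1\ d),
\]
followed by $2m$ further copies of $(1\,2)$. The preimage of $\Delta$ is connected of genus $m$ with $d$ boundary circles, and the pulled back bundle is trivial over it. Its complement consists of $d$ copies of $B\setminus\Delta$. So the pullback is described by $V^de^m$. By Riemann's existence theorem $B'\to B$ is a morphism of projective curves, and the pullback is again a Kodaira fibration.

(2) The base of $Ve$ is the connected sum of the base of $V$ and a torus with trivial monodromy. A cyclic cover of this torus of degree $N$ induces a cover of the connected sum. That cover is a torus with trivial monodromy to which $N$ copies of the base of $V$ are attached.
\end{proof}

\section{Classification of Bundles with Many Trivial Handles}\label{section classification}

Fix an admissible set $A$. The values of the letters in $A\times A$ form a symmetric subset of $\tG$. The subgroup they generate surjects onto $\Gamma$, so it contains $[\tG,\tG]=\tG$. Let $\|\cdot\|$ be the resulting word norm on $\tG$. The \emph{radius} of a word is
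\[
\rad(h_1\cdots h_n)=\max_{0\le j\le n}\|\val{h_1\cdots h_j}\|.
\]
Let $Z$ be the word consisting of the letters $(\alpha,1)$ for $\alpha\in A$, in some order. It is full, and each of its letters has value $1$.

\begin{lem}\label{geometry}
There is an integer $\kappa\ge2$ with the following properties.
\begin{enumerate}
\item Every $x\in H$ satisfies $|\sigma(x)|\le\kappa\|x\|$.
\item There are maps $\gamma_x\colon\N\to\tG$, for $x\in\tG$, with $\gamma_x(0)=1$ and $\gamma_x(t)=x$ for $t\ge\kappa(\|x\|+1)$, such that
\[
\|\gamma_x(t)^{-1}\gamma_y(t')\|\le\kappa\big(\|x^{-1}y\|+|t-t'|\big)\quad\text{for all }x,y,t,t'.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Push out $\tG$ along $\sigma\colon H\to\Z$ to get a central extension $\widehat\Gamma$ of $\Gamma$ by $\Z$. The map $\tG\to\widehat\Gamma$ has finite kernel and image of finite index. As $H^2(\Gamma,\Z)=\mathrm{Hom}(H,\Z)$, the extension $\widehat\Gamma$ is given up to sign by Meyer's signature cocycle, which is bounded \cite{meyer}. In the corresponding coordinates $\widehat\Gamma=\Gamma\times\Z$, multiplication by a generator changes the second coordinate by a bounded amount. This proves (1).

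Boundedness of the cocycle also implies that $\widehat\Gamma$, and hence $\tG$, is quasi-isometric to the direct product $\Gamma\times\Z$ \cite{gersten}. The group $\Gamma$ is automatic \cite{mosher}. An automatic group has normal forms of linearly bounded length that fellow travel synchronously \cite[Sections 2.3 and 2.5]{epstein}, and these give paths as in (2) for $\Gamma$. The existence of such paths passes to the product with $\Z$. It is also preserved by quasi-isometries, since one can transport the paths and correct their initial and final values by a bounded amount.
\end{proof}

The next proposition is a quantitative form of Lemma \ref{moves}(2). The number of trivial handles it requires does not depend on the lengths of the words. The first half of the proof is the familiar ladder argument for filling loops in a combable group.

\begin{prop}\label{classification}
Let $\mathcal{L}$ be a finite set of letters containing $A\times A$. There is a constant $C$ with the following property. Let $V$ and $V'$ be words in $\mathcal{L}$ of radius at most $\varrho$ with $\val V=\val{V'}$. If $i,i'\ge C(\varrho+1)$ and $\ell(V)+i=\ell(V')+i'$, then
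\[
VZe^i\simeq V'Ze^{i'}.
\]
\end{prop}

\begin{proof}
Let $\nu\ge1$ bound the norms of the values of the letters in $\mathcal{L}$, and put $R=\kappa^2(\nu+1)$. By a \emph{replacement} we mean substituting for a subword $P$ a word $Q$ of the same value, where $P$ and $Q$ are words in $\mathcal{L}$ of length at most $R$. Either may be empty.

For $x\in\tG$, let $u_t(x)$ be a shortest word in $A\times A$ of value $\gamma_x(t)^{-1}\gamma_x(t+1)$. It has length at most $\kappa$ and is empty for $t\ge\kappa(\|x\|+1)$. Thus $w_x=u_0(x)u_1(x)\cdots$ is a word of value $x$ and length at most $\kappa^2(\|x\|+1)$.

Suppose $h\in\mathcal{L}$ and $y=x\val h$, with $\|x\|,\|y\|\le\varrho$. We may assume that $\varrho$ is an integer. Put $T=\kappa(\varrho+1)$. For $0\le t<T$ let $v_t$ be a shortest word in $A\times A$ of value $\gamma_x(t)^{-1}\gamma_y(t)$, and put $v_T=h$. Each $v_t$ has length at most $\kappa\nu$. Consider the words
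\[
u_0(x)\cdots u_{t-1}(x)\;v_t\;u_t(y)\cdots u_{T-1}(y),\qquad 0\le t\le T.
\]
For $t=T$ this is $w_xh$, and for $t=0$ it is $w_y$. Passing from $t$ to $t-1$ replaces $u_{t-1}(x)v_t$ by $v_{t-1}u_{t-1}(y)$. All these words have length at most $\kappa(T+\nu)$.

Now insert $w_1$ at the front of $V$, which is one replacement, and absorb the letters of $V$ one at a time in this way. This joins $V$ to $w_{\val V}$ by replacements, through words of length at most $\ell(V)+\kappa(T+\nu)$. The same holds for $V'$, with the same final word. Put $n=\ell(V)+i$. Given any $m$, if $C$ is large enough in terms of $m$, $\kappa$ and $\nu$, then $V$ and $V'$ are joined by replacements through words of length at most $n-m$.

It remains to realize the replacements by diffeomorphisms. Only finitely many pairs $(P,Q)$ occur, and for each of them $PZ$ and $QZ$ are full words of the same value. By Lemma \ref{moves}(2) there is an $m$, depending only on $\mathcal{L}$ and $A$, such that
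\[
PZe^k\simeq QZe^{k'}\qquad\text{whenever } k\ge m \text{ and } k'=k+\ell(P)-\ell(Q).
\]
The word $Ze^k$ is closed, so by Lemma \ref{moves}(1) we can bring it to the place where it is needed and then take it back:
\[
W_1PW_2Ze^k\simeq W_1PZe^kW_2\simeq W_1QZe^{k'}W_2\simeq W_1QW_2Ze^{k'}.
\]
Choose $C$ for this value of $m$. Then the equivalence class of $WZe^{n-\ell(W)}$ stays the same as $W$ runs through the chain from $V$ to $V'$.
\end{proof}

\section{Random Surface Bundles}\label{section random}

A uniformly chosen element of $\Omega_b(A)$ is a word $W$ of $b$ independent uniform letters from $A\times A$, conditioned on being closed. We must estimate probabilities relative to this exponentially unlikely event.

Let $\tilde\mu$ be the law on $\tG$ of the value of one letter, and let $\mu$ be its image in $\Gamma$. Both measures are symmetric and give positive mass to the identity. Let $\widetilde{\mathsf M}$ and $\mathsf M$ be the associated self-adjoint convolution operators on $\ell^2(\tG)$ and $\ell^2(\Gamma)$, and let $r$ be the norm of $\mathsf M$. Kesten's formula \cite{kesten} states that $r=\lim\mu^{*2n}(1)^{1/2n}$, and likewise for $\tilde\mu$. It follows that the norm of $\widetilde{\mathsf M}$ is at most $r$, and that for the unconditioned word
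\begin{equation}\label{return}
\Pr(W\text{ is closed})=\mu^{*b}(1)=r^b\exp(o(b)).
\end{equation}

\begin{lem}\label{radius}
For every $\varepsilon>0$, almost every $W\in\Omega_b(A)$ satisfies $\rad(W)\le\varepsilon b$.
\end{lem}

\begin{proof}
Fix $1\le j\le b$, and let $\tilde\theta$ be the restriction of $\tilde\mu^{*j}$ to $\{x:\|x\|>\varepsilon b\}$. We use Carne's identity \cite{carne}
\[
(\widetilde{\mathsf M}/r)^j=\sum_{k\in\Z}q_j(k)\,T_{|k|}(\widetilde{\mathsf M}/r),
\]
where $T_k$ is the Chebyshev polynomial of degree $k$ and $q_j$ is the law of simple random walk on $\Z$ after $j$ steps. The operator $T_{|k|}(\widetilde{\mathsf M}/r)$ has norm at most $1$, and it sends $\delta_1$ to a function supported in the ball of radius $|k|$. Therefore
\[
\|\tilde\theta\|_2\le r^j\sum_{|k|>\varepsilon b}q_j(k)\le2r^j\exp(-\varepsilon^2b/2).
\]

Let $\theta$ be the image of $\tilde\theta$ in $\Gamma$. The support of $\tilde\theta$ lies in the ball of radius $b$. Since $\sigma$ has finite kernel, Lemma \ref{geometry}(1) shows that this ball meets each coset of $H$ in $O(b)$ points. Hence $\|\theta\|_2\le O(\sqrt b)\,\|\tilde\theta\|_2$. The probability that $W$ is closed and that the value of its prefix of length $j$ has norm greater than $\varepsilon b$ is
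\[
\sum_{y\in\Gamma}\theta(y)\,\mu^{*(b-j)}(y^{-1})\le\|\theta\|_2\,r^{b-j}\le O(\sqrt b)\,r^b\exp(-\varepsilon^2b/2).
\]
Summing over $j$ and dividing by \eqref{return} gives the result.
\end{proof}

The next lemma is a pattern theorem, in the spirit of Kesten's theorem for self-avoiding walks \cite{kesten2}.

\begin{lem}\label{patterns}
There is an $\eta>0$ such that the following hold.
\begin{enumerate}
\item For almost every $W\in\Omega_b(A)$ we have $W\simeq VZe^i$, where $i\ge\eta b$ and $V$ is a word in $A\times A$ with $\val V=\val W$ and $\rad(V)\le\rad(W)$.
\item As $b\to\infty$, the class $\val W$ becomes equidistributed in every finite quotient of $H$.
\item For every $s$, almost every $W$ satisfies $|\sigma(\val W)|>s$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $L\ge\ell(Z)$ so large that the values of the closed words of length $L$ in $A\times A$ generate $H$. This is possible because words can be padded with $e$. Let $\mathcal{P}$ be the set of these closed words. It contains $e^L$ and $Ze^{L-\ell(Z)}$. Cut $W$ into $n=\lfloor b/L\rfloor$ consecutive blocks of length $L$ and a remainder, and let $K$ be the number of closed blocks.

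Put $p=\mu^{*L}(1)>0$ and $\mathsf Q=\mathsf M^L-\frac p2I$. The operator $\mathsf Q$ is self-adjoint with nonnegative matrix entries, so every unit vector $\xi$ satisfies
\[
|(\mathsf Q\xi,\xi)|\le(\mathsf Q|\xi|,|\xi|)\le r^L-p/2.
\]
Replacing $\mathsf M^L$ by $\mathsf Q$ halves the weight of each closed block. Thus, for the unconditioned word,
\[
\mathbb{E}\big[2^{-K}\,\mathbf 1_{W\text{ closed}}\big]=(\mathsf Q^n\mathsf M^{b-nL}\delta_1,\delta_1)\le r^b\Big(1-\frac{p}{2r^L}\Big)^n.
\]
By \eqref{return} and Markov's inequality, there is an $\eta_0>0$ such that $K\ge\eta_0b$ for almost every $W\in\Omega_b(A)$.

Now condition on the positions of the closed blocks and on all letters outside them. Whether $W$ is closed does not depend on which elements of $\mathcal{P}$ occupy these positions. So the $K$ closed blocks are independent and uniform in $\mathcal{P}$.

By the law of large numbers, almost every $W$ has at least $\eta_0b/(2|\mathcal{P}|)$ blocks equal to $e^L$ and at least one block equal to $Ze^{L-\ell(Z)}$. Use Lemma \ref{moves}(1) to move one block of the second kind, followed by all those of the first kind, to the end of the word. These blocks have value $1\in\tG$, so deleting them preserves the value and does not increase the radius. This proves (1).

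Under the same conditioning, $\val W$ is a constant plus a sum of $K$ independent identically distributed elements of $H$. The support of their common law contains $0$ and generates $H$. Such sums equidistribute in every finite quotient as $K\to\infty$, which gives (2). Their signatures have positive variance, so (3) follows from the central limit theorem.
\end{proof}

\section{The Proportion of Kodaira Fibrations}\label{section main}

Let $\mathcal{F}$ be a finite set of classes of Kodaira fibrations with surjective monodromy, and put
\[
D(\mathcal{F})=\bigcup_{x\in\mathcal{F}}\Z x\subset\Halg.
\]
Each $\Z x$ has finite index in $H$. So $D(\mathcal{F})$ is a union of cosets of a subgroup of finite index, and it has a well-defined density in $\Halg$.

\begin{lem}\label{density}
The set $\mathcal{F}$ can be chosen so that this density is arbitrarily close to $1$.
\end{lem}

\begin{proof}
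Write $\Halg=\Z\oplus\Theta$, with $\Theta$ finite and $\sigma(1,0)>0$. By Proposition \ref{large classes} we may take $\mathcal{F}=\{(k,\tau):\sigma_0\le k\le n^2\}$. If $k=k_1k_2$ with $\sigma_0\le k_1\le n^2$ and $k_2$ prime to $|\Theta|$, then
\[
(k,\tau)=k_2\,(k_1,k_2^{-1}\tau)\in D(\mathcal{F}).
\]
Such a factorization exists when two conditions hold. First, $k$ has a prime factor in $[\sigma_0,n]$ that does not divide $|\Theta|$. Second, the part of $k$ composed of primes dividing $|\Theta|$ is at most $n$. Both conditions hold on sets of density tending to $1$ as $n\to\infty$, the first because the sum of the reciprocals of the primes diverges.
\end{proof}

We now give a deterministic criterion for a bundle to be a Kodaira fibration.

\begin{prop}\label{criterion}
Given $\mathcal{F}$ and $\eta>0$, there is an $\varepsilon>0$ such that the following holds for all large $b$. Let $VZe^i$ be a closed word of length $b$ in $A\times A$ with $i\ge\eta b$ and $\rad(V)\le\varepsilon b$. If $\val V\in D(\mathcal{F})$ and $|\sigma(\val V)|>\max_{x\in\mathcal{F}}\sigma(x)$, then $VZe^i$ is Kodaira.
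\end{prop}

\begin{proof}
For each $x\in\mathcal{F}$ fix a full Kodaira word $P_x$ of value $x$, and put $P_{-x}=P_x^-$. Let $\mathcal{L}$ consist of $A\times A$ and the letters of these finitely many words.

By hypothesis $\val V=dx$ with $x\in\pm\mathcal{F}$ and $d\ge2$. Lemma \ref{geometry}(1) gives $d\le|\sigma(\val V)|\le\kappa\varepsilon b$. So the length and the radius of $P_x^d$ are at most $C'\varepsilon b$, where $C'$ depends only on $A$ and the chosen words. Put $j=b-\ell(P_x^d)-\ell(Z)$. If $\varepsilon$ is small and $b$ is large, then $j\ge b/2$, and both $i$ and $j$ satisfy the bound in Proposition \ref{classification}. Hence
\[
VZe^i\simeq P_x^dZe^j.
\]
The words $P_xZ$ and $P_x$ are full and have the same value. By Lemma \ref{moves}(2) we have $P_xZe^j\simeq P_xe^{j+\ell(Z)}$ once $b$ is large. Therefore $VZe^i\simeq P_x^de^{j+\ell(Z)}$, and this word is Kodaira by Lemma \ref{covers}(1).
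\end{proof}

\begin{thm}\label{main theorem}
Let $g\ge3$ and let $A\subset\Gamma$ be admissible. There are subsets $\Omega_b^0\subset\Omega_b(A)$, with $|\Omega_b^0|/|\Omega_b(A)|\to1$, that have the following properties.
\begin{enumerate}
\item Every $\rho\in\Omega_b^0$ is surjective. Two elements of $\Omega_b^0$ define isomorphic oriented bundles if and only if they have the same class in $H$.
\item An element $\rho\in\Omega_b^0$ is Kodaira if and only if $c(\rho)\in\Halg$.
\item Every $\rho\in\Omega_b^0$ becomes Kodaira on some unramified cyclic cover of $\Sigma_b$ of degree $N_g$.
\end{enumerate}
Moreover, the proportion of elements of $\Omega_b(A)$ that are Kodaira tends to $1/N_g$.
\end{thm}

\begin{proof}
It suffices to find a set for each of the three properties and intersect them. Let $\eta$ be as in Lemma \ref{patterns}. By Lemmas \ref{radius} and \ref{patterns}, for every $\varepsilon>0$ almost every $W\in\Omega_b(A)$ satisfies
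\begin{equation}\label{shape}
W\simeq VZe^i,\qquad i\ge\eta b,\qquad\rad(V)\le\varepsilon b.
\end{equation}

(1) A word as in \eqref{shape} is full because $Z$ is. Let $C$ be the constant of Proposition \ref{classification} for $\mathcal{L}=A\times A$, and take $\varepsilon<\eta/C$. For large $b$, any two words as in \eqref{shape} with the same value are then equivalent. Conversely, isomorphic oriented bundles have the same class.

(2) If $\rho$ is Kodaira, then $c(\rho)\in\Halg$ by definition. For the converse, fix $\delta>0$. By Lemma \ref{density}, choose $\mathcal{F}$ so that $D(\mathcal{F})$ has density at least $1-\delta$ in $\Halg$. By \eqref{shape}, Lemma \ref{patterns}(3) and Proposition \ref{criterion}, the proportion of words that have class in $D(\mathcal{F})$ and are not Kodaira tends to $0$. By Lemma \ref{patterns}(2), the proportion with class in $\Halg\setminus D(\mathcal{F})$ has limit at most $\delta$. Since $\delta$ is arbitrary, the proportion of words that have class in $\Halg$ and are not Kodaira tends to $0$.

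(3) Put $N=N_g$ and let $W$ be as in \eqref{shape}. By Lemmas \ref{covers}(2) and \ref{moves}(1), the pullback to a suitable cyclic cover of degree $N$ is described by
\[
(VZe^{i-1})^Ne\simeq V'Ze^{i'},\qquad V'=(VZ)^{N-1}V,\qquad i'=N(i-1)+1.
\]
This word has length $b'=N(b-1)+1$ and class $N\val W\in\Halg$. For large $b$ we have $i'\ge\eta b'/2$ and $\rad(V')\le N\rad(V)\le2\varepsilon b'$. Take $\mathcal{F}$ as in (2) and apply Proposition \ref{criterion} with $\eta/2$ in place of $\eta$. For almost every $W$, it shows that the pullback is Kodaira provided $N\val W\in D(\mathcal{F})$. By Lemma \ref{patterns}(2), the class $N\val W$ equidistributes in the finite quotients of $NH$. So the proportion of words with $N\val W\notin D(\mathcal{F})$ has limit at most $\delta\,[\Halg:NH]$, and again $\delta$ is arbitrary.

Finally, Lemma \ref{patterns}(2) shows that the proportion of $\rho$ with $c(\rho)\in\Halg$ tends to $1/N_g$. Together with (2), this proves the last assertion.
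\end{proof}

For $g\ge4$ the map $\sigma/4$ identifies $H$ with $\Z$ and $\Halg$ with $N_g\Z$, so Theorem \ref{intro theorem} follows.

\begin{rem}
The proof also identifies the complex structures. For every $\delta>0$ there is a finite list of Kodaira fibrations, independent of $A$ and $b$, with the following property: for large $b$, all but a fraction $\delta$ of the Kodaira elements of $\Omega_b(A)$ are realized by ramified base changes of fibrations on the list. Their monodromy is onto $\Gamma$, so their connected monodromy group is $Sp(2g)$.
\end{rem}

\end{document}
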